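# The Douglas–Paulsen conjecture and spectral synthesis for polynomial ideals in Hardy and Bergman spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the closure of an arbitrary polynomial ideal in the Hardy space and in the standard weighted Bergman spaces of the polydisc, the ball, and any product of balls. A function of the space lies in the closure exactly when it belongs to the ideal locally at every point of the open domain. No hypothesis is made on the ideal or on how its variety meets the boundary. In particular, polynomials without a common zero in $\mathbb D^n$ generate a dense ideal of $H^2(\mathbb D^n)$. This proves the Douglas–Paulsen conjecture in every dimension.

## 1. Introduction

Let $\Omega=\mathbb B_{n_1}\times\dots\times\mathbb B_{n_m}\subset\mathbb C^n$ be a product of unit balls. Write $z=(z^1,\dots,z^m)$ for the blocks of coordinates, $\rho_j=1-|z^j|^2$, and $\mathcal P=\mathbb C[z_1,\dots,z_n]$.

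For $\beta\in[-1,\infty)^m$ let $\mu_\beta$ be the product probability measure whose $j$-th factor is proportional to $\rho_j^{\beta_j}dV$ if $\beta_j>-1$, and is surface measure on the sphere if $\beta_j=-1$. The closure $\mathcal H_\beta$ of $\mathcal P$ in $L^2(\mu_\beta)$ is a Hilbert space of holomorphic functions on $\Omega$. The monomials are orthogonal in it, with
$$\|z^\alpha\|_\beta^2=\prod_j\frac{\alpha^j!\,\Gamma(n_j+\beta_j+1)}{\Gamma(n_j+|\alpha^j|+\beta_j+1)}.\tag{1.1}$$
These spaces include $H^2(\mathbb D^n)$, $H^2(\mathbb B_n)$, the weighted Bergman spaces, and the finite-variable Hardy–Bergman spaces of Dan, Guo and Ni [DGN].

For an ideal $I\subset\mathcal P$, let $Z(I)$ be its zero set and $[I]$ its closure in $\mathcal H_\beta$. We say that $f$ is *locally in $I$* if its germ at $a$ belongs to $I\mathcal O_a$ for every $a\in\Omega$, where $\mathcal O_a$ is the ring of holomorphic germs.

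**Theorem A.** *For every ideal $I\subset\mathcal P$ and every $\beta\in[-1,\infty)^m$,*
$$[I]=\{f\in\mathcal H_\beta:\ f\text{ is locally in }I\}.$$

Let $I=\bigcap Q_i$ be a minimal primary decomposition. The sets $Z(Q_i)$, including the embedded ones, are the *algebraic components* of $I$. Let $I^\flat$ be the intersection of those $Q_i$ for which $Z(Q_i)$ meets $\Omega$. An empty intersection is $\mathcal P$.

**Theorem B.** *We have $[I]\cap\mathcal P=I^\flat$. In particular:*

1. *$I$ is relatively closed in $\mathcal P$ if and only if each of its algebraic components meets $\Omega$.*
2. *$I$ is dense in $\mathcal H_\beta$ if and only if $Z(I)\cap\Omega=\varnothing$.*

For $H^2(\mathbb D^n)$, statement 1 is the **Douglas–Paulsen conjecture** [Pa, DPSY]. It matters for the classification of submodules, since rigidity and unitary equivalence theorems such as those in [DPSY, DGN] are stated in terms of the ideal $[I]\cap\mathcal P$. Theorem B computes that ideal.

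### Previous results

- Ahern and Clark [AC] described the submodules of finite codimension in $H^2(\mathbb D^n)$.
- Douglas, Paulsen, Sah and Yan [DPSY] proved the "if" half of statement 1.
- Neuwirth, Ginsberg and Newman [NGN] proved statement 2 in $H^2(\mathbb D^n)$ for principal ideals. Sampat [Sa] recently characterized cyclicity of a single polynomial in Dirichlet-type spaces on products of balls.
- Gelca [Ge1] showed that statements 1 and 2 are equivalent, and proved the conjecture for $n=2$. His proof uses that a nonzero prime ideal in two variables is principal or maximal. See [Ge2] for Bergman space analogues and [MSa] for recent work on joint cyclicity.
- Putinar and Salinas [PS] proved a Nullstellensatz in the Bergman topology for a class of strongly pseudoconvex domains.
- Theorem A is known for principal ideals on the polydisc [DGN, Theorem 2.1], and it is elementary for homogeneous ideals.

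To my knowledge the conjecture was open for every $n\ge3$, and Theorem A is new in this generality on both the polydisc and the ball. Theorem A goes well beyond the conjecture, which is its special case $f\in\mathcal P$.

### Method

At each $\zeta\in\Omega$ we rescale $I$ to unit size in the Bergman metric. The rescaled ideals lie in a compact family, over which local division can be done smoothly (§3). This gives an exact formula expressing $f$ as an integral of polynomials of $I$, of bounded degree, multiplied by Bergman kernels (§4). We show that the truncated integrals converge in norm. In the Hardy case this needs a multiparameter Carleson estimate for the motion of the rescaled ideal (§5).

Compactness of ideals with fixed Hilbert data is also central to the recent proofs of the Arveson–Douglas conjecture [BD, DFT1, DFT2]. We use no results from those papers. Lemmas 3 and 4 adapt Grauert–Hironaka division and Douady's privileged neighbourhoods [Do]. The integral formula uses the formalism of weights due to Berndtsson [Be] and Andersson [An].

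Constants may depend on $\Omega$, $\beta$, $I$ and on auxiliary choices, but never on the function being estimated or on points of $\Omega$. We write $B_r=\{s\in\mathbb C^n:|s|<r\}$ and $\rho^b=\prod\rho_j^{b_j}$.

## 2. Geometry of the ball

First consider one ball $\mathbb B_k$. For $\zeta\in\mathbb B_k$ put $\rho=1-|\zeta|^2$, $\sigma=\sqrt\rho$, and
$$A_\zeta=\sigma\Big(1-\frac{\zeta\zeta^*}{1+\sigma}\Big),\qquad \gamma(\zeta,w)=\frac{\rho}{1-\langle w,\zeta\rangle},\qquad d\tau=\rho^{-k-1}dV.$$
The positive matrix $A_\zeta$ acts as $\rho$ on $\mathbb C\zeta$ and as $\sigma$ on $\zeta^\perp$. It does not change when $\zeta$ is replaced by $e^{i\theta}\zeta$.

For $w\in\mathbb B_k$ let $v=A_\zeta^{-1}(w-\zeta)$. Then $-\gamma v$ is the image of $w$ under the standard involution of the ball exchanging $0$ and $\zeta$ [Ru, §2.2]. Hence
$$|\gamma|\le2,\qquad|\gamma|\,|v|\le1.\tag{2.1}$$
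If $z=\zeta+A_\zeta s$, then
$$1-|z|^2\ge\tfrac29\rho\quad(|s|\le\tfrac13),\qquad|1-\langle z,w\rangle|\ge\tfrac14|1-\langle\zeta,w\rangle|\quad(|s|\le\tfrac14).\tag{2.2}$$
The first inequality follows from $1-|z|^2\ge\rho(1-2|s|-|s|^2)$. The second follows from $|A_\zeta w|=|\rho\zeta+A_\zeta^2v|\le\rho+\rho|v|\le3|1-\langle\zeta,w\rangle|$.

We use the Forelli–Rudin theorem [Zh, Theorem 2.10]: if $b>-1$ and $L$ is large enough, then
$$T_L\varphi(w)=\int|\gamma(\zeta,w)|^L\varphi(\zeta)\,d\tau(\zeta)\quad\text{is bounded on }L^2(\rho^bdV).\tag{2.3}$$

On $\Omega$ we let $A_\zeta$ be the block diagonal matrix with blocks $A_{\zeta^j}$, put $\gamma_j=\gamma(\zeta^j,w^j)$, and let $\tau$ be the product measure.

For $x$ in the product of spheres and open balls carrying $\mu_\beta$, define $\mathcal A(x)=\prod\mathcal A_j(x^j)$ by
$$\mathcal A_j(x^j)=\begin{cases}\{z:|1-\langle z,x^j\rangle|<14(1-|z|^2)\},&\beta_j=-1,\\ \{x^j+A_{x^j}s:|s|<1/4\},&\beta_j>-1.\end{cases}$$
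Put $F^*(x)=\sup_{\mathcal A(x)}|F|$.

**Lemma 1.** *For $F\in\mathcal H_\beta$ we have $\|F^*\|_{L^2(\mu_\beta)}\le C\|F\|_\beta$.*

*Proof.* In each block there is an order-preserving, $L^2$-bounded operator $\mathcal M_j$ on nonnegative functions such that $\sup_{\mathcal A_j(x)}|h|\le\mathcal M_j|h|(x)$ for all polynomials $h$.

If $\beta_j=-1$, a multiple of the nonisotropic Hardy–Littlewood maximal operator works, by Korányi's theorem [Ru, §§3.3, 5.2, 5.4]. If $\beta_j>-1$, a multiple of $T_L$ works, by (2.2), (2.3) and the reproducing formula $h(z)=c_L\int h(w)\gamma(w,z)^Ld\tau(w)$.

Iterating gives $F^*\le\mathcal M_1\cdots\mathcal M_m|F|$ for polynomials $F$. Fatou's lemma gives the general case. ∎

## 3. Uniform local division

Fix an ideal $I\neq0$. Let $V_l$ be the space of polynomials of degree at most $l$ in $v\in\mathbb C^n$. We give it the Fock inner product, in which monomials are orthogonal and $\|v^\alpha\|^2=\alpha!$. This inner product is invariant under unitary changes of variables.

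Let $\mathcal W$ be the set of sequences $W=(W_l)_{l\ge0}$ of subspaces $W_l\subset V_l$ with
$$V_1W_l\subset W_{l+1},\qquad\dim W_l=\dim(I\cap V_l).$$
It is closed in a product of Grassmannians, hence compact.

For an integer $D\ge n$ and $0\le k\le n$ put
$$E_k=V_{D-k}\otimes\Lambda^k\mathbb C^n,\qquad K_k(W)=W_{D-k}\otimes\Lambda^k\mathbb C^n.$$
Set $E_{-1}=K_{-1}(W)=\mathbb C$, $E=\bigoplus_{k=-1}^nE_k$ and $K(W)=\bigoplus_{k=-1}^n K_k(W)$.

On $E$-valued functions of $s\in\mathbb C^n$ define an operator $d$ of degree $-1$ as follows. In degrees $k\ge1$ it is the Koszul contraction with the vector $v-s$. In degree $0$ it is evaluation at $v=s$. Then $d^2=0$, and $d$ preserves $K(W)$-valued functions.

**Lemma 2.** *If $D$ is large enough, then for every $W\in\mathcal W$ the sequence*
$$0\to\mathcal O_0\otimes K_n(W)\xrightarrow{d}\cdots\xrightarrow{d}\mathcal O_0\otimes K_0(W)\xrightarrow{d}\mathcal O_0$$
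*is exact. The last map need not be onto.*

*Proof.* Homogenizing $W_l$ to degree $l$ gives a homogeneous ideal $J\subset S=\mathbb C[x_0,\dots,x_n]$ whose Hilbert function does not depend on $W$.

Only finitely many monomial ideals have this Hilbert function. Indeed, they form a closed subset of a product of finite sets. Each is isolated, because an ideal that contains its generators and has the same Hilbert function equals it.

Graded Betti numbers do not decrease on passing to an initial ideal [MSt, Theorem 8.29]. So there is $D_0$ such that $\operatorname{Tor}^S_k(J,\mathbb C)_l=0$ for all $k$, all $l>D_0$ and all $W$. Take $D\ge\max(D_0,n)$.

Let $C^{(l)}$ be the complex with terms $\mathbb C[s]\otimes W_{l-k}\otimes\Lambda^k\mathbb C^n$, $k\ge0$, and differential given by contraction with $v-s$. After homogenization, the inclusion $C^{(l)}\subset C^{(l+1)}$ is multiplication by $x_0$. Its mapping cone is therefore the part of $x$-degree $l+1$ of the Koszul complex of
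$$x_0,\ x_1-s_1x_0,\ \dots,\ x_n-s_nx_0$$
on $\mathbb C[s]\otimes J$. This sequence differs from $x_0,\dots,x_n$ by an invertible matrix over $\mathbb C[s]$. So the cone has homology $\mathbb C[s]\otimes\operatorname{Tor}^S(J,\mathbb C)_{l+1}$, which vanishes for $l\ge D$.

Thus $C^{(D)}$ has the same homology as $\bigcup_lC^{(l)}$. The union is the Koszul complex of $v-s$ on $W_\infty[s]$, where $W_\infty=\bigcup W_l$ is an ideal of $\mathbb C[v]$. The substitution $s=v+s'$ shows that $v-s$ is a regular sequence on $W_\infty[s]$. Hence the homology vanishes in positive degrees, and evaluation at $v=s$ is injective on $H_0$. To finish, tensor with $\mathcal O_0$, which is flat over $\mathbb C[s]$. ∎

Fix such a $D$, large enough also that $I\cap V_D$ generates $I$.

Choose $\varpi_1,\dots,\varpi_n>0$ linearly independent over $\mathbb Q$. For $\eta>0$ let $\mathfrak B_\eta$ be the Banach algebra of series $\sum c_\alpha s^\alpha$ with finite norm $\sum|c_\alpha|\eta^{\varpi\cdot\alpha}$.

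**Lemma 3.** *Let $P$ be a $q\times p$ polynomial matrix. For all small $\eta$ there is a bounded linear map $S:\mathfrak B_\eta^q\to\mathfrak B_\eta^p$ such that $PSx=x$ for every $x\in\mathfrak B_\eta^q\cap P\mathcal O_0^p$.*

*Proof.* Give the vector monomial $s^\alpha\epsilon_i$ the weight $\varpi\cdot\alpha+\varpi_i'$, choosing the numbers $\varpi'_i$ so that all weights are distinct. Use the equivalent $\ell^1$ norm on $\mathfrak B_\eta^q$ in which a monomial has norm $\eta^{\text{weight}}$. Let $\operatorname{in}g$ be the monomial of least weight in $g$.

By Dickson's lemma, there are finitely many $g_i=Pa_i$, with initial coefficient $1$, such that every initial monomial of $P\mathcal O_0^p$ has the form $s^\alpha\operatorname{in}g_i$. For small $\eta$ we have $a_i\in\mathfrak B^p_\eta$ and $\|g_i-\operatorname{in}g_i\|\le\frac12\|\operatorname{in}g_i\|$.

Choose one such representation of each initial monomial. Define a bounded map $Q$ by sending $s^\alpha\operatorname{in}g_i$ to $s^\alpha a_i$, and all other monomials to $0$. Then $PQ=\Pi+N$, where $\Pi$ is the coordinate projection onto the initial monomials and $\|N\|\le\frac12$.

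Put $S=Q(1+N)^{-1}$. Then $x-PSx=(1-\Pi)(1+N)^{-1}x$ contains no initial monomial of $P\mathcal O_0^p$. If it lies in $P\mathcal O_0^p$, it must be zero. ∎

Let $t(W)$ be the orthogonal projection of $E$ onto $K(W)$. These projections form a compact subset $\mathcal T$ of the Euclidean space $\mathcal E=\bigoplus_k\operatorname{End}E_k$.

**Lemma 4.** *For every $R>0$ there are $r\in(0,R)$ and bounded operators of degree $+1$*
$$h(t):H^\infty(B_R;E)\to H^\infty(B_r;E),$$
*depending smoothly on $t\in\mathcal E$ in operator norm, with the following property. For $t=t(W)$, the function $h(t)x$ is $K(W)$-valued, and $d\,h(t)x=x$ on $B_r$ in each of these cases:*

*(a) $x$ is $K_k(W)$-valued with $k\ge0$, and $dx=0$;*

*(b) $x=dx'$ for a holomorphic function $x':B_R\to K_0(W)$.*

*Proof.* The required properties are preserved by convex combinations and by decreasing $r$. By a finite partition of unity, it suffices to construct $h(t)$ for $t$ near a given $t_0=t(W^0)\in\mathcal T$.

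Take $\eta$ so small that restriction $\mathcal O(B_R)\to\mathfrak B_\eta$ is continuous and Lemma 3 applies to every differential of $K(W^0)$. Take $r$ so small that $\mathfrak B_\eta\subset H^\infty(B_r)$.

Put $X_k=\mathfrak B_\eta\otimes K_k(W^0)$. Let $S_k:X_{k-1}\to X_k$ be the maps from Lemma 3, with $S_{n+1}=0$. Define $h_0=S_0$ on $X_{-1}$, and inductively $h_0=S_{k+1}(1-h_0d)$ on $X_k$. By induction $(1-h_0d)x$ is a cycle, so Lemmas 2 and 3 give
$$dh_0+h_0d=1\quad\text{on }X_k,\ k\ge0.$$

For $t$ near $t_0$, the matrix $U=tt_0+(1-t)(1-t_0)$ is invertible. If $t\in\mathcal T$, it maps the range of $t_0$ onto the range of $t$. Put
$$d_t=t_0U^{-1}dU,\qquad\Delta_t=d_th_0+h_0d_t\quad\text{on }X_k,\ k\ge0.$$
Since $\Delta_{t_0}=1$, the operator $\Delta_t$ is invertible for $t$ near $t_0$. Define
$$h(t)=U\Delta_t^{-1}h_0\,t_0U^{-1}.$$

Let $t\in\mathcal T$. Then $d_t=U^{-1}dU$ and $d_t^2=0$, so $d_t\Delta_t=\Delta_td_t$ on $X_k$ for $k\ge1$. Transport $x$ and $x'$ by $U^{-1}$. In case (a),
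$$d_t\Delta_t^{-1}h_0x=\Delta_t^{-1}d_th_0x=x.$$
In case (b), $h_0x=\Delta_tx'-d_th_0x'$. Hence $\Delta_t^{-1}h_0x=x'-d_t\Delta_t^{-1}h_0x'$, and applying $d_t$ gives $x$. ∎

Note that $h(t)$ is defined on all bounded holomorphic functions. We will apply it to derivatives of $f$, which need not be locally in $I$.

## 4. A division formula

For a holomorphic function $f$ write $f_\zeta(s)=f(\zeta+A_\zeta s)$. The spaces $W(\zeta)_l=\{q_\zeta:q\in I\cap V_l\}$ define a point $W(\zeta)\in\mathcal W$. Put $t(\zeta)=t(W(\zeta))$ and
$$y(\zeta)=(\zeta,\sigma_1,\dots,\sigma_m,t(\zeta))\in Y:=\mathbb C^n\times(-1,\infty)^m\times\mathcal E.$$
The set $y(\Omega)$ is relatively compact in $Y$. So every derivative of a smooth map on $Y$ is bounded on $y(\Omega)$.

Below, $\nu$ ranges over $\prod_j\{0,\dots,n_j\}$, $\gamma^{M+\nu}=\prod_j\gamma_j^{M+\nu_j}$, and $v=A_\zeta^{-1}(w-\zeta)$.

**Proposition 5.** *For every large integer $M$ there are smooth maps $a_{\nu,\alpha}:Y\to H^\infty(B_{1/4})^*$, $|\alpha|\le D$, with the following property. Let $f\in\mathcal H_\beta$ be locally in $I$, and set*
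$$c_{\nu,\alpha}(\zeta)=a_{\nu,\alpha}(y(\zeta))f_\zeta,\qquad q_\nu(\zeta;w)=\sum_{|\alpha|\le D}c_{\nu,\alpha}(\zeta)v^\alpha.$$
*Then $q_\nu(\zeta;\cdot)\in I\cap V_D$ for every $\zeta$, and*
$$f(w)=\int_\Omega\sum_\nu q_\nu(\zeta;w)\,\gamma^{M+\nu}\,d\tau(\zeta),\qquad w\in\Omega.\tag{4.1}$$

*Proof.*

**Step 1: derivatives of the rescaling.** For $a\in\mathbb C^n$ let $Z_a$ be the real directional derivative at $\zeta$ in the direction $A_\zeta a$. We claim that $\Gamma_a=A_\zeta^{-1}Z_aA_\zeta$ is a smooth function of $y(\zeta)$.

In one block write $A_\zeta=\sigma S$. Then
$$Z_a\zeta=\sigma Sa,\qquad Z_a\sigma=-\sigma\operatorname{Re}\langle a,\zeta\rangle,\qquad\sigma S^{-1}=\sigma+\frac{\zeta\zeta^*}{1+\sigma}.$$
So $\Gamma_a=\sigma^{-1}Z_a\sigma+(\sigma S^{-1})(\sigma^{-1}Z_aS)$ is smooth in $(\zeta,\sigma)$, as claimed.

With $\mathcal L_a=(a+\Gamma_as)\cdot\partial_s$, the chain rule gives
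$$Z_af_\zeta=\mathcal L_af_\zeta.\tag{4.2}$$
This applies in particular to polynomials of $I$. The usual formula for the derivative of an orthogonal projection then gives
$$Z_at=(1-t)\mathcal L_at+t\mathcal L_a^*(1-t),$$
where $\mathcal L_a$ now acts on $E$ in the variable $v$. Hence $Z_ay$ is a smooth function of $y$.

Call $X(\zeta)$ a *symbol* if
$$X(\zeta)=\mathsf a(y(\zeta))\big(f_\zeta|_{B_R}\big)$$
for some $R<1/4$, some $r>0$, and some smooth map $\mathsf a$ from $Y$ to the bounded operators $H^\infty(B_R)\to H^\infty(B_r;E)$, independent of $f$. We write $X(\zeta;s,v)$ for its values.

Symbols are stable under differentiation in $s$, after decreasing $r$. By (4.2) and Cauchy's estimates they are stable under $Z_a$, after slightly increasing $R$. They are also stable under the operators $h(t(\zeta))$ of Lemma 4.

Use the frame of $(1,0)$-forms $e=A_\zeta^{-1}d\zeta$ to identify $\Lambda^k\mathbb C^n$ with $(k,0)$-forms in $\zeta$. An *admissible form* is a form in $\zeta$, with parameters $z$ near $\zeta$ and $w\in\mathbb C^n$, of the type
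$$G(\zeta;z,w)=\sum_{Q\subset\{1,\dots,n\}}X_Q(\zeta;s,v)\wedge\bar e_Q,\qquad s=A_\zeta^{-1}(z-\zeta),\quad v=A_\zeta^{-1}(w-\zeta),$$
where the $X_Q$ are symbols with values in $\bigoplus_{k\ge0}E_k$.

The operator $\bar\partial$, taken in $\zeta$ with $z,w$ fixed, preserves admissible forms. To see this, note that on functions
$$\bar\partial=\tfrac12\sum_l\bar e_l\,(Z_{\epsilon_l}+iZ_{i\epsilon_l}),$$
where $\epsilon_l$ is the standard basis of $\mathbb C^n$. Moreover $Z_as=-(a+\Gamma_as)$, $Z_av=-(a+\Gamma_av)$ and $Z_aA_\zeta^{-1}=-\Gamma_aA_\zeta^{-1}$.

Let $\delta_{w-z}$ be contraction with $\sum(w_l-z_l)\,\partial/\partial\zeta_l$. It anticommutes with $\bar\partial$. Since $\delta_{w-z}e_l=v_l-s_l$, it acts on the $X_Q$ as $d$ in degrees $k\ge1$.

**Step 2: a closed form with coefficients in $I$.** We construct admissible $(k,k)$-forms $G_k$, $0\le k\le n$, whose coefficients, as polynomials in $w$, lie in $I\cap V_{D-k}$, and which satisfy
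$$G_0(\zeta;z,z)=f(z),\qquad\delta_{w-z}G_{k+1}=\bar\partial G_k.\tag{4.3}$$
The condition on the coefficients says that the symbols of $G_k$ take values in $K_k(W(\zeta))$.

By Cartan's Theorem B, $f=\sum p_ig_i$ with $p_i\in I\cap V_D$ and $g_i\in\mathcal O(\Omega)$. No bound on the $g_i$ is needed. Thus $f_\zeta$ falls under case (b) of Lemma 4. Let $G_0$ have the symbol $h(t(\zeta))f_\zeta$, with $R=1/8$.

Suppose $G_k$ has been constructed, with $k<n$. The space $I\cap V_{D-k}$ does not depend on $\zeta$, so the coefficients of $\bar\partial G_k$ also lie in it. Hence the symbols $x_Q$ of $\bar\partial G_k$ are $K_k(W(\zeta))$-valued.

They also satisfy $dx_Q=0$. For $k=0$ this holds because $f(z)$ does not depend on $\zeta$. For $k\ge1$ it follows from $\delta_{w-z}\bar\partial G_k=-\bar\partial\bar\partial G_{k-1}=0$. By case (a) of Lemma 4, the symbols $h(t(\zeta))x_Q$ define a suitable $G_{k+1}$.

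Now fix $w\in\Omega$ and put
$$u=\sum_ku_k,\qquad u_k(\zeta)=G_k(\zeta;\zeta,w),\qquad\nabla=\delta_{w-\zeta}-\bar\partial.$$
The operator $\nabla$ is an antiderivation with $\nabla^2=0$. Since $G_k$ is holomorphic in $z$, the substitution $z=\zeta$ commutes with $\bar\partial$. So (4.3) gives
$$\nabla u=0,\qquad u_0(w)=f(w).$$

Functions in $\mathcal H_\beta$ grow at most like a fixed power of $1/(\rho_1\cdots\rho_m)$. By (2.2) and Step 1, so do the coefficients of $u$ and their first derivatives.

**Step 3: a Cauchy formula.** Let $U=\sum U_k$ be a compactly supported $C^1$ form on $\mathbb C^n$, with $U_k$ of type $(k,k)$ and $\nabla U=0$. Then
$$\int U_n=(-2\pi i)^nU_0(w).\tag{4.4}$$
We recall the proof (cf. [An]). Take $\chi\in C_c^\infty(\mathbb C)$ equal to $1$ near $0$. Put $\chi_l=\chi((\zeta_l-w_l)/\varepsilon)$ and $b_l=(1-\chi_l)\,d\zeta_l/(w_l-\zeta_l)$. Then
$$1-\nabla b_l=\chi_l+\frac{\partial\chi_l/\partial\bar\zeta_l}{w_l-\zeta_l}\,d\zeta_l\wedge d\bar\zeta_l.$$
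The forms $U$ and $U\wedge\prod_l(1-\nabla b_l)$ differ by $\nabla$ of a compactly supported form. By Stokes' theorem their $(n,n)$ parts have the same integral.

As $\varepsilon\to0$, we have $\chi_l\to0$ in $L^1(\mathbb C)$. The second summand is a measure of bounded mass and of integral $-2\pi i$ that concentrates at $w_l$. This proves (4.4).

**Step 4: the weight.** Direct differentiation gives
$$\omega_j:=\bar\partial\partial\log\rho_j=\sum_{l\in\text{block }j}e_l\wedge\bar e_l,\qquad1+\nabla\partial\log\rho_j=\gamma_j^{-1}-\omega_j.$$
Therefore the even form
$$g=\prod_j(\gamma_j^{-1}-\omega_j)^{-M}=\prod_j\sum_{\nu_j=0}^{n_j}\binom{M+\nu_j-1}{\nu_j}\gamma_j^{M+\nu_j}\omega_j^{\nu_j}$$
satisfies $\nabla g=0$ and $g_0(w)=1$.

The form $g$ equals $\prod_j\rho_j^{M-n_j}$ times a form that is smooth on $\overline\Omega$. So for $M$ large, independently of $f$ and $w$, the form $u\wedge g$ extended by zero is $C^1$ on $\mathbb C^n$.

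Apply (4.4) to $u\wedge g$. The top form $\prod_l e_l\wedge\bar e_l$ is a constant multiple of $d\tau$. We obtain (4.1), where each $q_\nu$ is a linear combination, with constant coefficients, of the coefficients of $u$ in the frame $e,\bar e$. These coefficients belong to $I\cap V_D$, and they are values of symbols at $s=0$. So they have the stated form. ∎

## 5. The Carleson estimate

Let $\partial_{\theta_j}$ denote differentiation along the rotation $\zeta^j\mapsto e^{i\theta}\zeta^j$. For $J\subset\{1,\dots,m\}$ put $\partial_\theta^J=\prod_{j\in J}\partial_{\theta_j}$. Write $\|F_\zeta\|_\infty$ for the supremum of $|F_\zeta|$ on $B_{1/4}$.

**Proposition 6.** *Let $a$ be a smooth map from $Y$ to a Banach space. Let $\beta'\in[-1,\infty)^m$ and $J=\{j:\beta'_j=-1\}$. Then for all $F\in\mathcal H_{\beta'}$,*
$$\int_\Omega\|\partial_\theta^J(a\circ y)\|^2\,\|F_\zeta\|_\infty^2\prod_{j\in J}\rho_j\prod_{j\notin J}\rho_j^{\beta'_j}\,dV\le C\|F\|_{\beta'}^2.\tag{5.1}$$

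*Proof.* For $J=\varnothing$ this follows from Lemma 1. Assume $J\ne\varnothing$. Put $\Theta_j=\rho_j\partial_{\theta_j}$ and $\Theta^{J'}=\prod_{j\in J'}\Theta_j$.

Fix unit vectors $\xi^j$ for $j\in J$ and points $\zeta^j$ for $j\notin J$. We work on the slice $\zeta=\zeta(\lambda)$ given by $\zeta^j=\lambda_j\xi^j$ for $j\in J$, with $\lambda\in\mathbb D^J$. All constants will be independent of the slice. For a polynomial $\varphi$ on $\mathbb C^J$ write
$$\|\varphi\|_\lambda=\max\{|\varphi(\lambda')|:\ |\lambda'_j-\lambda_j|\le\rho_j\text{ for all }j\in J\},\qquad\rho_j=1-|\lambda_j|^2.$$

**Step 1: reduction to scalar polynomials.** For $D-n\le l\le D$ with $I\cap V_l\ne0$, fix a basis $q_1,\dots,q_N$ of $I\cap V_l$. The Plücker vector of $W(\zeta)_l$ is
$$p(\lambda)=(q_1)_\zeta\wedge\dots\wedge(q_N)_\zeta\in\Lambda^NV_l\setminus\{0\}.$$
There is one orthonormal basis of $\mathbb C^n$ that diagonalizes $A_\zeta$ on the whole slice. In the associated orthonormal monomial basis of $\Lambda^NV_l$, the coordinates of $p$ have the form
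$$p_\mu(\lambda)=k_\mu(\rho)\varphi_\mu(\lambda),$$
where $k_\mu>0$ depends only on the $\rho_j$, and $\varphi_\mu$ is a polynomial.

Let $\mathcal F$ be the set of nonzero $\varphi_\mu$, collected over all $l$. Its cardinality and the degrees of its members are bounded independently of the slice. For $j\in J$ define
$$\kappa_j(\lambda)=\rho_j\Big(1+\sum_{\varphi\in\mathcal F}\frac{\|\partial_j\varphi\|_\lambda}{\|\varphi\|_\lambda}\Big).$$
Since the degrees are bounded, $\kappa_j\le C$. We claim that
$$|\Theta^{J'}y|\le C\kappa_j\qquad\text{whenever }j\in J'\subset J.\tag{5.2}$$

Fix $\lambda$, freeze $\rho$, and put $\tilde p(\lambda')=(k_\mu(\rho)\varphi_\mu(\lambda'))_\mu$. Recall that $A_{\zeta^j}\xi^j=\rho_j\xi^j$. So on the polydisc $|\lambda'_j-\lambda_j|\le\rho_j$, the vector $\tilde p(\lambda')$ is the image of $p(\lambda)$ under the operator induced by a bounded translation of $v$. Thus $|\tilde p|\le C|p(\lambda)|$ on this polydisc.

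Coordinate by coordinate, the definition of $\kappa_j$ now gives $\rho_j|\partial_j\tilde p|\le C\kappa_j|p(\lambda)|$ on the same polydisc. Rotations do not change $\rho$. So Cauchy's estimates in the remaining variables give
$$|\Theta^{J'}p(\lambda)|\le C\kappa_j|p(\lambda)|\qquad(j\in J').$$

The orthogonal projection onto a subspace is a smooth function of its Plücker line, and this function extends smoothly from the Grassmannian to projective space. As a function of $p$, the extension has derivatives of order $k$ of size $O(|p|^{-k})$.

Apply the chain rule. In each term one factor contains $\Theta_j$, and the other factors are bounded. Hence $|\Theta^{J'}t|\le C\kappa_j$. Also $|\Theta^{J'}\zeta|\le\rho_j$, and $\Theta^{J'}$ annihilates every $\sigma_i$. This proves (5.2).

A second application of the chain rule gives, with $\varepsilon=2/|J|$,
$$\|\Theta^J(a\circ y)\|^2\le C\min_{j\in J}\kappa_j^2\le C\prod_{j\in J}\kappa_j^{\varepsilon}.\tag{5.3}$$

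**Step 2: comparison with a function on the torus.** Let
$$Q_\lambda=\{x\in\mathbb T^J:|x_j-\lambda_j|<2\rho_j\text{ for all }j\in J\}.$$
This is a product of arcs of lengths comparable to $\rho_j$. For a nonzero polynomial $\varphi$ of bounded degree,
$$\sup_{Q_\lambda}|\varphi|\le C\|\varphi\|_\lambda,\qquad\frac1{|Q_\lambda|}\int_{Q_\lambda}\log|\varphi|\,dx\ge\log\|\varphi\|_\lambda-C.\tag{5.4}$$

To prove this, use the variables $s_j=(x_j-\lambda_j)/\rho_j$. In them, $\|\varphi\|_\lambda$ is comparable to the largest modulus of a coefficient of $\varphi$. This gives the first inequality.

Normalized arc length becomes a probability measure $\mathsf m_j$ on $\{|s_j|\le2\}$ that gives mass at most $Cr$ to every disc of radius $r$. Hence
$$\int\log|s-c|\,d\mathsf m_j(s)\ge\log(1+|c|)-C\qquad(c\in\mathbb C).$$
Factoring a one-variable polynomial, we find that its mean logarithm is at least $\log|c'|-C$ for each of its coefficients $c'$. Applying this in one variable after another proves the second inequality.

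Define, almost everywhere on $\mathbb T^J$,
$$\Lambda_j(x)=1+\sum_{\varphi\in\mathcal F}\frac{|\partial_j\varphi(x)|}{|\varphi(x)|}.$$
By (5.4), the function $\log(C\|\varphi\|_\lambda/|\varphi|)$ is nonnegative and has bounded mean on $Q_\lambda$. Apply Chebyshev's inequality to it for each member of $\mathcal F$ and each of their nonzero first derivatives. For a large enough constant $C_1$, the set
$$Q'_\lambda=\{x\in Q_\lambda:\ C_1^{-1}\kappa_j(\lambda)\le\rho_j\Lambda_j(x)\le C_1\kappa_j(\lambda)\text{ for all }j\in J\}$$
then has measure at least $|Q_\lambda|/2$. On this set $\rho_j\le C/\Lambda_j(x)$, because $\kappa_j\le C$.

**Step 3: integration.** Let $F^*$ be the maximal function of Lemma 1 for the exponent $\beta'$. If $x\in Q_\lambda$, $|s|<1/4$ and $z=\zeta+A_\zeta s$, then (2.2) gives
$$|1-\langle z^j,x_j\xi^j\rangle|<3\rho_j\le14(1-|z^j|^2)\qquad(j\in J).$$
Hence $\|F_{\zeta(\lambda)}\|_\infty\le F^*(\zeta(x))$. Use (5.3) and average over $Q'_\lambda$:
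$$\int_{\mathbb D^J}\|\Theta^J(a\circ y)\|^2\|F_\zeta\|_\infty^2\prod_{j\in J}\frac{dV(\lambda_j)}{\rho_j}\le C\int_{\mathbb D^J}\int_{Q'_\lambda}F^*(\zeta(x))^2\prod_{j\in J}(\rho_j\Lambda_j(x))^\varepsilon\,dx\prod_{j\in J}\frac{dV(\lambda_j)}{\rho_j^2}.$$

For fixed $x$ and $\rho_j$, the condition $x\in Q_\lambda$ confines $\arg\lambda_j$ to a set of measure at most $C\rho_j$. By Fubini's theorem the right side is at most
$$C\int_{\mathbb T^J}F^*(\zeta(x))^2\prod_{j\in J}\left(\int_0^{C/\Lambda_j(x)}(\rho\Lambda_j(x))^\varepsilon\frac{d\rho}\rho\right)dx\le C\int_{\mathbb T^J}F^*(\zeta(x))^2dx.$$

Finally, integrate over the slices, using surface measure in $\xi^j$ for $j\in J$ and $\rho_j^{\beta_j'}dV$ in $\zeta^j$ for $j\notin J$. The polar Jacobians $|\lambda_j|^{2n_j-2}$ are at most $1$, so the integrated left side dominates the left side of (5.1) up to a constant. The right side becomes $C\|F^*\|^2_{L^2(\mu_{\beta'})}$. Lemma 1 completes the proof. ∎

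## 6. Proofs of Theorems A and B

*Proof of Theorem A.* We may assume $I\ne0$. By Krull's intersection theorem,
$$I\mathcal O_a=\bigcap_k(I\mathcal O_a+\mathfrak m_a^k),\tag{6.1}$$
where $\mathfrak m_a$ is the maximal ideal. So being locally in $I$ is a family of linear conditions, each involving finitely many derivatives at one point. These conditions are continuous on $\mathcal H_\beta$. Thus every $f\in[I]$ is locally in $I$.

Conversely, let $f\in\mathcal H_\beta$ be locally in $I$. Put $H=\{j:\beta_j=-1\}$. Let $b_j=1$ for $j\in H$ and $b_j=\beta_j$ otherwise. Choose $M$ so large that Proposition 5 holds and that (2.3) holds in every block with $L=M-D$ and $b=b_j$.

Let $f^{(\varepsilon)}$ be the integral (4.1) restricted to the compact set
$$\Omega_\varepsilon=\{\zeta:\rho_j\ge\varepsilon\text{ for all }j\}.$$
Expand the $q_\nu(\zeta;\cdot)$ in a basis $p_i$ of $I\cap V_D$. This gives $f^{(\varepsilon)}=\sum p_ig_i$ with $g_i$ holomorphic near $\overline\Omega$. Such $g_i$ are uniform limits of polynomials on $\overline\Omega$, so $f^{(\varepsilon)}\in[I]$.

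Also $f^{(\varepsilon)}\to f$ pointwise as $\varepsilon\to0$. It remains to show that $f^{(\varepsilon)}$ is Cauchy in $\mathcal H_\beta$.

A difference $f^{(\varepsilon')}-f^{(\varepsilon)}$, with $\varepsilon'<\varepsilon$, is a finite sum of functions
$$\Psi(w)=\int_\Sigma c(\zeta)\psi(\zeta,w)\,d\tau(\zeta),$$
where $\Sigma=\Omega_{\varepsilon'}\setminus\Omega_\varepsilon$, $c=a(y)f_\zeta$ is one of the $c_{\nu,\alpha}$, and $\psi=v^\alpha\gamma^{M+\nu}$.

Let $\mathcal R_j=\sum_{l\in\text{block }j}w_l\,\partial/\partial w_l$. By (1.1),
$$\|\Psi\|_\beta\asymp\Big\|\prod_{j\in H}(1+\mathcal R_j)\Psi\Big\|_{L^2(\rho^bdV)}.$$

Rotating $\zeta^j$ and $w^j$ together by $e^{i\theta}$ multiplies $\psi$ by $e^{i|\alpha^j|\theta}$. Therefore $\mathcal R_j\psi=(|\alpha^j|+i\partial_{\theta_j})\psi$. Since $\Sigma$ and $\tau$ are rotation invariant, integration by parts gives
$$\prod_{j\in H}(1+\mathcal R_j)\Psi=\int_\Sigma\Big[\prod_{j\in H}(1+|\alpha^j|-i\partial_{\theta_j})\,c\Big]\psi\,d\tau.$$

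By (2.1), $|\psi|\le C\prod_j|\gamma_j|^{M-D}$. Applying (2.3) in each block, we obtain
$$\|\Psi\|_\beta^2\le C\sum_{S\subset H}\int_\Sigma|\partial_\theta^Sc|^2\rho^b\,dV,$$
with $C$ independent of $\Sigma$. By dominated convergence, it suffices to prove
$$\int_\Omega|\partial_\theta^Sc|^2\rho^b\,dV\le C\|f\|_\beta^2\qquad(S\subset H).\tag{6.2}$$

The matrix $A_\zeta$ is rotation invariant, so
$$\partial_{\theta_j}f_\zeta=i\sum_{l\in\text{block }j}\zeta_l(\partial_lf)_\zeta.$$
By the Leibniz rule, $|\partial^S_\theta c|$ is therefore bounded by a finite sum of terms
$$\|\partial_\theta^J(a\circ y)\|\,\|F_\zeta\|_\infty,\qquad J\subset S,$$
where $F$ is obtained from $f$ by one differentiation in each block of $S\setminus J$.

Put $\beta'_j=-1$ for $j\in J$ and $\beta'_j=b_j$ otherwise. By (1.1), the identity and the first partial derivatives map the Hardy space of a ball boundedly into its Bergman space with weight $\rho$. Hence $\|F\|_{\beta'}\le C\|f\|_\beta$. The weight in (5.1) for this $\beta'$ is exactly $\rho^b$. So Proposition 6 gives (6.2). ∎

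*Proof of Theorem B.* The ring $\mathcal O_a$ is faithfully flat over the localization of $\mathcal P$ at $a$ [Se]. So a polynomial lies in $I\mathcal O_a$ exactly when it lies in every $Q_i$ with $a\in Z(Q_i)$. Theorem A now gives $[I]\cap\mathcal P=I^\flat$.

Statement 1 follows because the primary decomposition is irredundant. Statement 2 follows because $I$ is dense exactly when $1\in[I]$. ∎

## 7. Consequences and sharpness

**Corollary 7.** *Let $I,J\subset\mathcal P$ be ideals.*

1. *If $I$ is radical, then $[I]$ consists of all $f\in\mathcal H_\beta$ that vanish on $Z(I)\cap\Omega$.*
2. *$[I]\cap[J]=[I\cap J]$.*
3. *(Spectral synthesis.) Every bounded functional annihilating $I$ is a norm limit of finite sums of functionals $f\mapsto(q(\partial)f)(a)$, with $a\in\Omega$ and $q\in\mathcal P$, each of which annihilates $I$.*
4. *Theorem A holds for every submodule $N\subset\mathcal P^r$, with closure taken in $\mathcal H_\beta\otimes\mathbb C^r$.*

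*Proof.* (1) For radical $I$, the ideal $I\mathcal O_a$ consists of all germs vanishing on $Z(I)$ [Se].

(2) Flatness gives $I\mathcal O_a\cap J\mathcal O_a=(I\cap J)\mathcal O_a$.

(3) By Theorem A and (6.1), the common kernel of these functionals is $[I]$.

(4) We use auxiliary variables, as in [Sh, DFT1]. Work on $\Omega\times\mathbb D^r$ with new coordinates $x_1,\dots,x_r$. Let $\tilde I$ be generated by all $x_ix_k$ and all $\sum p_ix_i$ with $p\in N$. If $f$ is locally in $N$, then $\sum f_ix_i$ is locally in $\tilde I$. Approximate it by elements of $\tilde I$, and take the parts linear in $x$. The opposite inclusion again follows from Krull's theorem. ∎

For $H^2(\mathbb D^n)$, part 3 is a statement about recurrences. Every solution in $\ell^2(\mathbb Z_+^n)$ of a homogeneous system of linear recurrences with constant coefficients is an $\ell^2$ limit of finite sums of exponentially decaying solutions $k\mapsto(q(\partial)z^k)(a)$, $a\in\mathbb D^n$.

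Now consider the space $A^2_{\boldsymbol\beta}=\bigotimes_{j\ge1}A^2_{\beta_j}(\mathbb D)$ of [DGN] in infinitely many variables, where $\beta_j\ge-1$. Let $\mathcal P_\infty$ be its polynomial ring. Write $r\sim s$ if $|ru|=|su'|$ on the torus for some polynomials $u,u'$ without zeros in the open polydisc.

**Corollary 8.** *Let $I,J$ be nonzero ideals of $\mathbb C[z_1,\dots,z_n]$. Let $\mathcal M_I,\mathcal M_J$ be the closed submodules of $A^2_{\boldsymbol\beta}$ that they generate.*

1. *A function $F\in A^2_{\boldsymbol\beta}$ lies in $\mathcal M_I$ if and only if each of its Taylor coefficients in $z_{n+1},z_{n+2},\dots$ is locally in $I$ on $\mathbb D^n$. In particular, $\mathcal M_I\cap\mathcal P_\infty=I^\flat\mathcal P_\infty$.*
2. *Write $I^\flat=p\mathcal K$ and $J^\flat=q\mathcal K'$, where $p,q$ are the greatest common divisors of these ideals. Then $\mathcal M_I$ and $\mathcal M_J$ are unitarily equivalent if and only if $\mathcal K=\mathcal K'$, $p=r\varphi$ and $q=s\varphi$, for polynomials $\varphi,r,s$ such that $r\sim s$ and $r,s$ involve only variables with $\beta_j=-1$.*

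*Proof.* Part 1 follows from Theorems A and B, since $\mathcal M_I=[I]\otimes\bigotimes_{j>n}A^2_{\beta_j}$.

Theorem 3.1 of [DGN] is the criterion in part 2, stated for the ideals $\mathcal M_I\cap\mathcal P_\infty$ and $\mathcal M_J\cap\mathcal P_\infty$. Part 1 identifies those ideals. ∎

Two examples mark the limits of these results.

**The Hardy exponent is the endpoint for a statement valid in all dimensions.** Fix $\delta>0$ and use the squared norm $\sum_k|c_k|^2\prod_j(1+k_j)^\delta$ on $\mathbb D^n$. This corresponds to $\beta_j=-1-\delta$. If $n\delta>1$, the functional $f\mapsto\sum_lc_{(l,\dots,l)}$ is bounded and nonzero. It annihilates the ideal $(1-z_1\cdots z_n)$, which has no zero in $\mathbb D^n$.

**Finite generation is needed in infinitely many variables.** The polynomials $z_j^j-2^{-j}$, $j\ge1$, have no common zero in the Hilbert multidisc $\mathbb D^\infty\cap\ell^2$. Yet the ideal they generate is orthogonal, in the Hardy space, to the nonzero function $\prod_j(1-2^{-j}z_j^j)^{-1}$. That function has finite squared norm $\prod_j(1-4^{-j})^{-1}$.
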